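# Unbounded global solutions of the supercritical heat equation in a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p>(n+2)/(n-2)$, every global solution of $u_t=\Delta u+u^p$ with zero boundary values on a bounded convex domain is bounded. It has been an open problem whether convexity can be dropped. We show that it cannot. For every $n\ge 11$ and every $p$ at or above the Joseph–Lundgren exponent, we construct a smooth bounded domain, diffeomorphic to a ball, that carries positive global classical solutions whose supremum grows exponentially.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. We consider classical solutions of

$$u_t=\Delta u+u^p\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad u(0)=u_0\ge0,\quad u_0\in L^\infty(\Omega).\tag{1}$$

Put $p_S=\frac{n+2}{n-2}$. Put $p_{JL}=1+4\frac{n-4+2\sqrt{n-1}}{(n-2)(n-10)}$ for $n\ge11$, and $p_{JL}=\infty$ for $n\le 10$.

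### The problem and previous results

Must a solution that exists for all time be bounded? The question goes back to Ni, Sacks and Tavantzis [NST].

- For $p<p_S$ the answer is yes [G].
- For $p=p_S$ it is no, in a ball [GV] and in general domains when $n\ge5$ [CDM].
- For $p>p_S$ and **convex** $\Omega$ it is yes. This is due to Chou, Du and Zheng [CDZ] and to Blatt and Struwe [BS]; see also [S].

Whether the last result holds without convexity is posed as an open problem by Souplet [S, Remark 3.2(iv)]. Quittner and Souplet list it as still open in August 2026 [QS2, Remark 2.3(i)]. The best result for general domains is their theorem that an unbounded global solution, if one exists, is a threshold: all larger data blow up and all smaller data decay [QS1, Theorem 1].

Supercritical growth in infinite time is known for other problems. It occurs in the whole space [PY], and in a ball when the boundary value is positive or the source is exponential [DGLV, KO]. In the examples in a ball, the solution approaches a stable radial singular steady state from below. This is not possible for (1). The radial singular steady state never vanishes, and every positive finite-energy steady state $v$ of (1) is unstable, since $\int(|\nabla v|^2-pv^{p+1})<0$.

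### Results

We answer the question in the negative.

**Theorem 1.** *Let $n\ge11$ and $p\ge p_{JL}$. There are a bounded $C^\infty$ domain $\Omega\subset\mathbb R^n$, with closure diffeomorphic to a closed ball, and an unbounded set $\Sigma\subset(0,\infty)$ with the following property. For each $\sigma\in\Sigma$, problem (1) has a positive global classical solution with*

$$\lim_{t\to\infty}t^{-1}\log\|u(t)\|_\infty=\sigma .$$

*If $p>p_{JL}$, then moreover $ce^{\sigma t}\le\|u(t)\|_\infty\le Ce^{\sigma t}$.*

We do not decide whether such examples exist for $p_S<p<p_{JL}$. Section 6 shows that our mechanism cannot operate in that range.

Write $r=|x|$ and

$$m=\frac2{p-1},\qquad L^{p-1}=m(n-2-m),\qquad S=Lr^{-m}.$$

For $p>n/(n-2)$ we have $-\Delta S=S^p$ away from $0$. Call $(\Omega,u_*)$ a *singular pair* if $\Omega\ni0$ is a bounded $C^\infty$ domain and $u_*\in C^2(\overline\Omega\setminus\{0\})$ satisfies

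$$-\Delta u_*=u_*^p,\quad u_*>0\ \text{ in }\Omega\setminus\{0\},\qquad u_*=0\ \text{ on }\partial\Omega,$$

$$|u_*-S|+r|\nabla(u_*-S)|=O(r^2)\quad\text{as }r\to0.\tag{2}$$

**Theorem 2.** *For $n\ge4$ and $p>n/(n-2)$ there is a singular pair with $\overline\Omega$ diffeomorphic to a closed ball.*

For $p>p_S$, the condition $p\ge p_{JL}$ is equivalent to $pL^{p-1}\le(n-2)^2/4$, with equality exactly at $p_{JL}$. In that range set

$$\nu=\sqrt{\tfrac{(n-2)^2}4-pL^{p-1}},\qquad\gamma=\tfrac{n-2}2-\nu,\qquad\ell=\gamma-m.$$

Then $\gamma(n-2-\gamma)=(m+2)(n-2-m)$. Since $s(n-2-s)$ increases on $[0,\frac{n-2}2]$, we have $\gamma>m$. The same identity then gives $\gamma>m+2$, that is, $\ell>2$.

**Theorem 3.** *Let $p\ge p_{JL}$ and let $(\Omega,u_*)$ be any singular pair. For infinitely many eigenvalues $\mu>0$ of the linearization at $u_*$ (the operator $A$ of Section 3), problem (1) has a positive global classical solution that converges to $u_*$ locally uniformly in $\overline\Omega\setminus\{0\}$. It grows as in Theorem 1, with $\sigma=m\mu/\ell$.*

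Theorem 1 follows from Theorems 2 and 3.

### Method

The key device comes from Ben Belgacem and Majdoub [BM, Theorem 1.9 and Corollary 1.3], and has a semilinear precedent in [W]. A supersolution lying just below the singular steady state is glued to a regular steady state. This turns a gap below the singular solution into an $L^\infty$ bound.

We make that device local and quantitative (Section 4). Global existence then reduces to keeping $u<u_*$ on one small sphere. We achieve this by a topological choice of finitely many unstable modes, as in the blow-up constructions of Herrero and Velázquez [HV].

The domain is essentially a ball with many thin radial needles removed. The needles act as an absorption term, an idea from homogenization [CM]. We construct the solution first and define $\Omega$ as its positivity set, so no nondegeneracy of a Dirichlet problem is needed.

## 2. Proof of Theorem 2

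Let $f(s)=\max(s,0)^p$.

### Step 1. A radial model with absorption

We claim that there are $R>1$, a smooth function $g>0$ on $[1,R+1]$, extended by zero, and a radial $v\in C^1(0,R]$ such that

$$v=S\ \text{ on }(0,1],\qquad\Delta v+f(v)=g,\qquad v'<0\ \text{ on }(0,R],\qquad v(R)<0 .$$

Continue $S$ from $(0,1]$ to $[1,R_1]$ by the harmonic function $v_0=c_1+c_2r^{2-n}$, where $c_2=mL/(n-2)$ and $c_1=L-c_2>0$. The junction is $C^1$. For $r>R_1$, continue by solving $\Delta v_0+f(v_0)=0$.

As $R_1\to\infty$, $v_0(R_1+\cdot)$ converges locally uniformly to the solution of $y''=-f(y)$, $y(0)=c_1$, $y'(0)=0$. This solution becomes negative. So we can fix $R_1<R$ with $v_0(R)<0$. Also $v_0'<0$, since $r^{n-1}v_0'$ is nonincreasing.

Thus $v_0$ has the required properties with right side $g_0=v_0^p\mathbf 1_{[1,R_1]}$. Replace $g_0$ by a smooth positive $g$ close to it in $L^1(1,R+1)$, keeping the Cauchy data at $r=1$. The claim follows by continuous dependence.

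### Step 2. A right inverse

We use weighted spaces in the manner of [CHS]. Let $\mathcal X\subset C^1(\overline B_R\setminus\{0\})$ and $\mathcal Y$ be the Banach spaces with norms

$$\|w\|_{\mathcal X}=\sup r^{-k}(|w|+r|\nabla w|),\qquad\|G\|_{\mathcal Y}=\|r^{-k}G\|_{L^{2n}(B_R)}.$$

Fix $k\in\frac12+\mathbb N$ with $k>2+4\sup r^2f'(v)$. We construct a bounded linear map $\mathcal T:\mathcal Y\to\mathcal X$ such that $w=\mathcal TG$ solves

$$-\Delta w-f'(v)w=G\quad\text{in }B_R\setminus\{0\}.$$

No boundary condition is imposed.

Extend $G$ and $f'(v)$ by zero, and put $s=\log r$ and $w=r^k\zeta$. The equation becomes $-P\zeta-r^2f'(v)\zeta=r^{2-k}G$ on $\mathbb R\times\mathbb S^{n-1}$, where

$$P=(\partial_s+k)(\partial_s+k+n-2)+\Delta_{\mathbb S^{n-1}}.$$

At frequency $\tau$ in $s$ and on spherical harmonics of degree $j$, the symbol of $P$ is $(i\tau+k-j)(i\tau+k+j+n-2)$. Its modulus is at least $k/2$. A Neumann series and Hölder's inequality give a solution with

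$$\|\zeta\|_{L^2(r^{-n}dx)}\le C\|r^{2-k}G\|_{L^2(r^{-n}dx)}\le C\|G\|_{\mathcal Y}.$$

Rescaled interior $W^{2,2n}$ estimates on dyadic annuli give $\|w\|_{\mathcal X}\le C\|G\|_{\mathcal Y}$.

### Step 3. Concentrating the absorption on needles

Let $\Gamma=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$, and let $\tilde g(s)=s^{n-1}g(s)$. For $\omega\in\mathbb S^{n-1}$ put

$$I_\omega=\{s\omega:1\le s\le R+1\},\qquad K_\omega(x)=\int_1^{R+1}\Gamma(x-s\omega)\tilde g(s)\,ds.$$

For $x\in\overline B_R$ with $d=\operatorname{dist}(x,I_\omega)>0$, we have

$$K_\omega\asymp d^{3-n},\qquad|\nabla K_\omega|\asymp d^{2-n},\qquad\omega\cdot\nabla K_\omega\ge-C(1+K_\omega).\tag{3}$$

To see this, let $\bar s\omega$ be the point of $I_\omega$ nearest to $x$. Then $|x-s\omega|\asymp d+|s-\bar s|$, which gives the first estimate and the upper bound in the second. Also $(x-\bar s\omega)\cdot(x-s\omega)\ge d^2$, so

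$$d\,|\nabla K_\omega|\ge-(x-\bar s\omega)\cdot\nabla K_\omega\ge cd^2\int_1^{R+1}|x-s\omega|^{-n}ds\ge cd^{3-n}.$$

The third estimate follows from an integration by parts:

$$\omega\cdot\nabla K_\omega=\tilde g(1)\Gamma(x-\omega)-\tilde g(R+1)\Gamma(x-(R+1)\omega)+\int_1^{R+1}\Gamma(x-s\omega)\tilde g'(s)\,ds.$$

Let $\{\omega_j\}$ be a maximal $h$-separated subset of $\mathbb S^{n-1}$. Its Voronoi cells $D_j$ have areas $\varepsilon_j\asymp h^{n-1}$. Define

$$P_h=\int_{\mathbb S^{n-1}}K_\omega\,d\omega-\sum_j\varepsilon_jK_{\omega_j}.$$

The integral equals $\Gamma*g$. Hence $-\Delta P_h=g$ off the needles $I_{\omega_j}$, and $P_h\to-\infty$ at the needles. As $h\to0$, we have $P_h\to0$ in $C^1(\overline B_{1/2})$. We also claim that

$$|P_h+\varepsilon_jK_{\omega_j}|+|\nabla(P_h+\varepsilon_jK_{\omega_j})|\to0\quad\text{uniformly for }\tfrac12\le r\le R,\ \ x/r\in D_j.\tag{4}$$

Write $\hat x=x/r$, so that $\operatorname{dist}(x,I_\omega)\ge c|\hat x-\omega|$. For $i\ne j$ we have $|\hat x-\omega_i|\ge h/2$, hence $|\hat x-\omega|\le3|\hat x-\omega_i|$ for $\omega\in D_i$. By (3), the cells within distance $\delta$ of $\hat x$ contribute to (4) at most

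$$C\int_{|\omega-\hat x|\le\delta+2h}|\omega-\hat x|^{2-n}d\omega\le C(\delta+h).$$

For fixed $\delta$, the remaining cells contribute Riemann-sum errors of equicontinuous functions. This proves (4).

In particular $P_h\le o(1)$ on $\overline B_R$. The integral of $\varepsilon_jK_{\omega_j}$ over the region in (4) is $O(h^{n+1})$, and there are $O(h^{1-n})$ such regions. So $P_h\to0$ in $L^1(B_R)$.

### Step 4. An exact solution

Let $0\le\chi\le1$ be smooth, equal to $0$ on $B_{1/4}$ and to $1$ outside $B_{1/2}$. The function

$$u_*=v+\chi P_h+w$$

solves $-\Delta u_*=f(u_*)$ off the needles and the origin if $w=\mathcal T\mathcal M_h(w)$, where

$$\mathcal M_h(w)=f(v+\chi P_h+w)-f(v)-f'(v)w+2\nabla\chi\cdot\nabla P_h+P_h\Delta\chi .$$

The function $\mathcal M_h(0)$ vanishes on $B_{1/4}$, is uniformly bounded, and tends to zero in measure. Hence $\|\mathcal M_h(0)\|_{\mathcal Y}\to0$.

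On the ball $\|w\|_{\mathcal X}\le\delta$, the Lipschitz constant of $\mathcal M_h$ is at most $\|\Lambda\|_{L^{2n}(B_R)}$, where

$$\Lambda(x)=\sup_{|s|\le\delta r^k}|f'(v+\chi P_h+s)-f'(v)|.$$

On $B_{1/4}$ we have $\Lambda\le C\delta r^{k+m-2}\le C\delta$ for small $\delta$. Elsewhere $\Lambda$ is uniformly bounded and tends to zero in measure as $(\delta,h)\to0$.

For small $h$, the contraction principle therefore gives a solution $w$, and $\|w\|_{\mathcal X}\to0$ as $h\to0$. Since $k>2$, (2) holds. Off the needles and the origin, $u_*\in C^{3,\alpha}_{\rm loc}$ for some $\alpha>0$.

### Step 5. Absence of critical points

We claim that for small $h$, $\nabla u_*\ne0$ off the needles and the origin.

For $r\le1/2$ we have $\partial_ru_*=v'+o(1)<0$. Suppose that $\nabla u_*(x)=0$ with $r\ge1/2$ and $\hat x\in D_j$. By (4), $\varepsilon_j\nabla K_{\omega_j}=\nabla v+o(1)$ at $x$. So (3) gives $h^{n-1}d^{2-n}\asymp1$, where $d=\operatorname{dist}(x,I_{\omega_j})$. Thus $d=o(1)$ and $\varepsilon_jK_{\omega_j}\le Cd=o(1)$. The last inequality in (3) now gives

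$$0=\omega_j\cdot\nabla u_*\le v'(r)\,\omega_j\cdot\hat x+C\varepsilon_j(1+K_{\omega_j})+o(1)<0,$$

a contradiction.

### Step 6. The domain

Fix a small $h$. The function $u_*:\overline B_R\to[-\infty,+\infty]$ is continuous. It is negative on $\partial B_R$ and on the needles, and equals $+\infty$ only at $0$. Let $\Omega=\{u_*>0\}$.

The boundary is $C^\infty$. Indeed, near a boundary point we may write the level set $\{u_*=s\}$, after a rotation, as $x_n=\psi(x',s)$. Then $\psi\in C^{3,\alpha}$ solves an elliptic equation $\sum a_{ij}(\nabla\psi)\psi_{ij}=f(s)$ with smooth $a_{ij}$. The right side does not depend on $x'$. Repeated differentiation in $x'$ and Schauder estimates show that $\psi$ is $C^\infty$ in $x'$.

For large $M$, the set $\{u_*\ge M\}\subset B_{1/4}$ is bounded by a smooth radial graph, so it is diffeomorphic to a closed ball. The set $\{0\le u_*\le M\}$ is compact and contains no critical point. The flow of a smooth vector field close to $-\nabla u_*$ identifies it with a collar. Hence $\overline\Omega$ is diffeomorphic to a closed ball. ∎

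## 3. Linearization at a singular pair

In Sections 3–5, $p\ge p_{JL}$ and $(\Omega,u_*)$ is a singular pair. For a solution $u\ge0$ of (1), put

$$z=r^\gamma(u_*-u).$$

A direct computation gives, away from $0$,

$$z_t=\Delta_\gamma z+Qz-F,\tag{5}$$

where

$$\Delta_\gamma=\Delta-2\gamma r^{-2}x\cdot\nabla,\qquad Q=p(u_*^{p-1}-S^{p-1}),$$

$$F=F(x,z)=r^\gamma\big[u^p-u_*^p-pu_*^{p-1}(u-u_*)\big]\ge0.$$

By (2), $q_0:=\|Q\|_\infty$ is finite. On radial functions, $\Delta_\gamma=\partial_r^2+\frac{1+2\nu}r\partial_r$.

From now on $\|\cdot\|_s$ and $\langle\cdot,\cdot\rangle$ refer to the finite measure $r^{-2\gamma}dx=r^{1+2\nu}dr\,d\omega$ on $\Omega$. Let $A=-\Delta_\gamma-Q$ be the self-adjoint operator defined by closing the form $\int(|\nabla z|^2-Qz^2)r^{-2\gamma}dx$ on $C_c^\infty(\Omega)$.

The weight is an $A_2$ weight, so $\|z\|_s\le C\|\nabla z\|_2$ for some $s>2$ [FKS]. By standard semigroup theory [D, Chapters 1–2]:

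- $e^{-tA}$ preserves positivity and has norm at most $e^{q_0t}$ on $L^1$ and on $L^\infty$;
- $e^{-tA}$ maps $L^1$ boundedly into $L^\infty$ for $t>0$.

Hence $A$ has discrete spectrum and bounded eigenfunctions. By elliptic regularity these are $C^1$ on $\overline\Omega\setminus\{0\}$.

If $u_0\in C(\overline\Omega)$ vanishes on $\partial\Omega$, then $z_t+Az=-F$ holds in $L^2$. Indeed, for $t>0$ the function $z(t)$ is Lipschitz and vanishes on $\partial\Omega$. Near $0$ we have $\nabla z=O(r^{\ell-1})$ and $F=O(r^{\ell-2})$ with $\ell>2$, so integration by parts produces no term at the origin. Moreover $z$ and $F$ are continuous in $t\ge0$ with values in $L^\infty$. In particular Duhamel's formula applies.

**Lemma 4.** *There is $\alpha\in(0,1)$ such that every eigenfunction $\phi$ extends continuously to $0$, with $|\phi(x)-\phi(0)|\le C_\phi r^\alpha$. Infinitely many eigenvalues have an eigenfunction with $\phi(0)\ne0$.*

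*Proof.* The function $r^{-2\nu}$, or $-\log r$ if $\nu=0$, is annihilated by $\Delta_\gamma$ and tends to $+\infty$ at $0$. So the maximum principle holds for bounded functions on punctured balls. Since $\Delta_\gamma\phi$ is bounded and $\Delta_\gamma r^2=4(1+\nu)$, we get

$$\operatorname{osc}_{B_s}\phi\le\operatorname{osc}_{\partial B_s}\phi+Cs^2.$$

Apply Harnack's inequality to $\phi-\inf_{B_{2s}}\phi$ on the rescaled annulus $B_{2s}\setminus B_{s/2}$. It gives $\operatorname{osc}_{\partial B_s}\phi\le\vartheta\operatorname{osc}_{B_{2s}}\phi+Cs^2$, with $\vartheta=\vartheta(n,p)<1$. Iteration proves the first assertion.

Let $(e_j)$ be an orthonormal eigenbasis, and suppose that $e_j(0)=0$ for all $j>J$. Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $0$. Since $A\zeta$ is bounded, $e^{-tA}\zeta\to\zeta$ uniformly as $t\to0$. For $t>0$, the eigenfunction expansion of $e^{-tA}\zeta$ converges uniformly. Evaluating at $0$ and letting $t\to0$ gives

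$$1=\sum_{j\le J}\langle\zeta,e_j\rangle e_j(0).$$

This is false when $\|\zeta\|_2$ is small. ∎

Let $\rho\in(0,1)$ be so small that $\overline B_\rho\subset\Omega$, $q_0\rho^2\le1$, and $S/2\le u_*\le2S$ in $B_\rho$. Since $(1-y)^p-1+py\le Cy^2$ on $[0,1]$,

$$0\le F(x,z)\le C_F\,r^{-2-\ell}z^2\qquad\text{if }r\le\rho\text{ and }0\le z\le r^\gamma u_*.\tag{6}$$

Since $f'$ is locally Hölder continuous,

$$0\le F(x,z)\le C|z|^{\min(p,2)}\qquad\text{if }r\ge\rho/2,\ |z|\le1\text{ and }u\ge0.\tag{7}$$

## 4. Glued barriers

Let $U$ be the radial solution of $\Delta U+U^p=0$ with $U(0)=1$, and put $Z(s)=s^\gamma(S(s)-U(s))$. We use the following classical facts [GNW, W]:

- $0<U<S$ for $p\ge p_{JL}$;
- $Z$ is bounded if $p>p_{JL}$;
- $Z(s)\le C\log(2+s)$ if $p=p_{JL}$.

Call $\delta$ *admissible* if $0<\delta<1$, or if $\delta=0$ and $p>p_{JL}$.

**Lemma 5.** *Let $\delta$ be admissible. For all small $\lambda>0$ there is $W_\lambda\in C(\overline B_\rho)$ that is locally the minimum of at most two classical solutions of $-\Delta W\ge W^p$, and that satisfies*

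$$0\le W_\lambda\le C\lambda^{-m},\qquad 0\le u_*-W_\lambda\le C\lambda^{\ell-\delta}r^{-\gamma}\quad\text{for }r\ge C\lambda .$$

*Proof.* We first choose $s_1<s_2$ and a nondecreasing function $\kappa\ge0$ on $[s_1,\infty)$ such that

$$\kappa\le\min\{Cs^\delta,\tfrac L4s^\ell\},\qquad\Delta_\gamma\kappa\ge4C_Fs^{-2-\ell}\kappa^2,\qquad\kappa(s_1)<Z(s_1),\qquad\kappa(s_2)>Z(s_2).$$

If $\delta>0$, take $s_1=1$ and $\kappa=\tau s^\delta$ with $\tau$ small. Here $\Delta_\gamma\kappa=\tau\delta(\delta+2\nu)s^{\delta-2}$.

If $\delta=0$, take $\kappa=B(1-(s_1/s)^{\nu_1})$ with $B=2\sup Z$, $\nu_1=\min(\nu,1)$ and $s_1$ large. Here $\Delta_\gamma\kappa=B\nu_1(2\nu-\nu_1)s_1^{\nu_1}s^{-2-\nu_1}$.

In both cases any sufficiently large $s_2$ works.

For $s_1\lambda\le r\le\rho$ set

$$\underline z=\lambda^\ell(1+q_0r^2)\kappa(r/\lambda),\qquad V_\lambda=u_*-r^{-\gamma}\underline z.$$

Then $0\le\underline z\le\frac L2r^\ell\le r^\gamma u_*$. With $s=r/\lambda$, the monotonicity of $\kappa$ and (6) give

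$$\Delta_\gamma\underline z+Q\underline z\ge4C_F\lambda^{\ell-2}s^{-2-\ell}\kappa^2+(4q_0-2q_0)\lambda^\ell\kappa\ge F(x,\underline z).$$

So $V_\lambda\ge0$ is a stationary supersolution.

Let $U_\lambda=\lambda^{-m}U(r/\lambda)$. On the sphere $r=s\lambda$ with $s$ fixed, (2) gives

$$\lambda^{-\ell}r^\gamma(V_\lambda-U_\lambda)\to Z(s)-\kappa(s)\quad\text{as }\lambda\to0.$$

Thus, for small $\lambda$, $U_\lambda<V_\lambda$ at $r=s_1\lambda$ and $U_\lambda>V_\lambda$ at $r=s_2\lambda$. Define

$$W_\lambda=\begin{cases}U_\lambda,&r\le s_1\lambda,\\ \min(U_\lambda,V_\lambda),&s_1\lambda\le r\le s_2\lambda,\\ V_\lambda,&r\ge s_2\lambda.\end{cases}$$

The bounds follow from $U_\lambda\le\lambda^{-m}$, $V_\lambda\le2S$ and $\kappa\le Cs^\delta$. ∎

**Corollary 6.** *Let $u\ge0$ solve (1) on $[0,T]$. Assume that $u_0$ is continuous, vanishes near $0$, and satisfies $u_0<u_*$ on $\overline B_\rho\setminus\{0\}$. If $z\ge\varepsilon$ on $\partial B_\rho\times[0,T]$ with $\varepsilon\in(0,1]$, then for every admissible $\delta$,*

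$$u\le u_*\quad\text{and}\quad u\le C(u_0,\delta)\,\varepsilon^{-m/(\ell-\delta)}\qquad\text{in }B_\rho\times[0,T].$$

*The constant does not depend on $T$.*

*Proof.* By Lemma 5, $u_0\le W_\lambda$ for all $\lambda\le\lambda_0(u_0,\delta)$. Also $u\le W_\lambda$ on $\partial B_\rho\times[0,T]$ if $\lambda\le c\,\varepsilon^{1/(\ell-\delta)}$. For all such $\lambda$, comparison gives $u\le W_\lambda$. Letting $\lambda\to0$ gives the first bound. The largest allowed $\lambda$ gives the second. ∎

## 5. Proof of Theorem 3

### Modes

By Lemma 4, there are infinitely many eigenvalues $\mu>0$, other than the lowest one, on whose eigenspace evaluation at $0$ is not identically zero. Fix one of them.

Choose orthonormal eigenfunctions $\phi,\phi_1,\dots,\phi_N$ spanning the spectral subspace of $(-\infty,\mu]$, such that

$$A\phi=\mu\phi,\quad\phi(0)>0,\qquad A\phi_i=\mu_i\phi_i,\qquad\phi_i(0)=0\ \text{ whenever }\mu_i=\mu.$$

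Let $\Pi$ be the projection onto their orthogonal complement, and let $\mu'>\mu$ be the next eigenvalue. Then

$$\|e^{-tA}\Pi\|_{L^1\to L^1}\le Ce^{-\mu't}.\tag{8}$$

For $t\le1$ this holds because the eigenfunctions are bounded. For $t\ge1$, factor through $L^2$.

Choose $c_0\in(0,1)$ and shrink $\rho$ so that $\phi\ge3c_0$ on $\overline B_\rho$. Fix $\theta>0$ with $2\theta<\min(p-1,\alpha/\ell)$, and with $\theta\ell<\nu$ if $\nu>0$. Define

$$\beta_i(a)=\begin{cases}a|\log a|^{-1/2},&\mu_i<\mu,\\ a^{1+\theta},&\mu_i=\mu.\end{cases}$$

For a solution of (1), write

$$a(t)=\langle z,\phi\rangle,\qquad\eta=z-a\phi,\qquad Y_i(t)=\frac{\langle z,\phi_i\rangle}{\beta_i(a)},\qquad|Y|=\max_i|Y_i|.$$

### Initial data

Let $a_0>0$ be small, and put $s_0=a_0^{1/(2\ell)}$ and $\varepsilon_0=|\log a_0|^{-1/2}$. For $\xi\in[-2,2]^N$ set

$$y=a_0\phi+\sum_i\xi_i\beta_i(a_0)\phi_i,$$

$$z_0=\min\{y,\ r^\gamma u_*,\ a_0^2+(r-s_0)_+\},\qquad u_0=u_*-r^{-\gamma}z_0 .$$

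Unless indicated, constants below are independent of $a_0$, $\xi$ and time. The symbol $o(1)$ refers to $a_0\to0$.

We have $z_0=y$ for $r\ge2s_0$. Indeed, $|y|\le Ca_0\le s_0$, and $r^\gamma u_*\ge\frac L2a_0^{1/2}$ for $2s_0\le r\le\rho$. For $r\ge\rho$, use $|y|\le Ca_0\operatorname{dist}(x,\partial\Omega)$ and Hopf's lemma for $u_*$.

On $\overline B_\rho$ we have $y\ge2c_0a_0$. So $u_0\ge0$ vanishes where $2Lr^\ell\le a_0^2$, vanishes on $\partial\Omega$, and satisfies the hypotheses of Corollary 6. It depends continuously on $\xi$ in $C(\overline\Omega)$.

Finally, $z_0\le y$ and $\|y-z_0\|_1\le Ca_0s_0^2=Ca_0^{1+1/\ell}$. Since $\theta<1/\ell$, it follows that

$$\begin{gathered}a(0)=a_0(1+o(1)),\qquad Y(0)=\xi+o(1),\qquad\|\Pi z_0\|_1\le Ca_0^{1+1/\ell},\\ \eta(0)\le C\varepsilon_0a_0\ \text{ in }\Omega,\qquad|\eta(0)|\le C\varepsilon_0a_0\ \text{ in }\Omega\setminus B_{\rho/2}.\end{gathered}\tag{9}$$

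### A priori estimates

Let $u$ be the solution with datum $u_0$. Call $T$ *good* if it is smaller than the maximal existence time and, on $[0,T]$,

$$0<a\le2a_0,\qquad|Y|\le3,\qquad\eta\le2c_0a\ \text{ in }\Omega,\qquad\eta\ge-2c_0a\ \text{ in }\Omega\setminus B_\rho.\tag{10}$$

**Proposition 7.** *If $a_0$ is small enough and $T$ is good, then the following hold on $[0,T]$.*

(a) *$a'/a=-\mu+O(|\log a|^{-1})$. If $p>p_{JL}$, the error is $O(a^{2\theta})$.*

(b) *If $|Y_i(t)|\ge1$, then $(Y_i^2)'(t)>0$.*

(c) *$\eta\le c_0a$ in $\Omega$, and $\eta\ge-c_0a$ in $\Omega\setminus B_\rho$.*

(d) *$\|u(t)\|_\infty\le C(u_0,\delta)\,a(t)^{-m/(\ell-\delta)}$ for every admissible $\delta$.*

*Proof.* By (10), $z\ge c_0a>0$ on $\partial B_\rho$. Corollary 6 gives $z\ge0$ in $B_\rho$. Together with $u\ge0$ and (10), this yields

$$0\le z\le C\min(a,r^\ell)\ \text{ in }B_\rho,\qquad|z|\le Ca\ \text{ in }\Omega.\tag{11}$$

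**The nonlinear term.** By (6) and (7),

$$\begin{aligned}F&\le Cr^{-2-\ell}\min(a,r^\ell)^2\le Ca^{1+2\theta}r^{-2-2\theta\ell}&&\text{in }B_\rho,\\ F&\le Ca^{1+2\theta}&&\text{in }\Omega\setminus B_{\rho/2}.\end{aligned}\tag{12}$$

Integrating against $r^{1+2\nu}dr\,d\omega$ gives

$$\|r^\alpha F\|_1\le Ca^{1+2\theta},\qquad\text{and}\qquad\|F\|_1\le Ca^{1+2\theta}\ \text{ if }\nu>0.\tag{13}$$

We claim that in all cases

$$\|F\|_1\le Ca/|\log a|.\tag{14}$$

Only the case $\nu=0$ needs proof. There (12) gives $\|F\|_1\le Ca$. Since

$$a'=-\mu a-\langle F,\phi\rangle,\tag{15}$$

we have $|a'|\le Ca$. Put $\lambda(t)=(a/|\log a|)^{1/\ell}$, so that $|\lambda'|\le C\lambda$. Consider

$$\bar z=C_1(2-K_1r^2)\,\lambda^\ell\log(er/\lambda)\qquad\text{for }\lambda(t)\le r\le\rho_1:=K_1^{-1/2}.$$

Here $-\Delta_\gamma\bar z\ge2K_1\bar z$ and $|\bar z_t|\le C\bar z$, with $C$ independent of $K_1$ and $C_1$. Fix $K_1\ge\rho^{-2}$ so large that $\bar z$ is a supersolution of $\partial_t-\Delta_\gamma-Q$. By (5), $z$ is a subsolution.

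For large $C_1$ and small $a_0$, we have $z\le\bar z$ on the parabolic boundary:

- At $r=\lambda$, (11) gives $z\le C\lambda^\ell$.
- At $r=\rho_1$, we have $z\le Ca$ and $\log(er/\lambda)\ge c|\log a|$. The same holds at $t=0$ for $r\ge s_0$.
- At $t=0$ and $r\le s_0$, we have $z_0\le a_0^2\le\lambda^\ell$.

Therefore $z\le\bar z$. By (6) and (12),

$$\|F\|_1\le C\int_0^\lambda r^{\ell-1}dr+C\lambda^{2\ell}\int_\lambda^\infty r^{-1-\ell}\log^2(er/\lambda)\,dr+Ca^{1+2\theta}\le C\lambda^\ell .$$

This is (14).

**Proof of (a) and (d).** Assertion (a) follows from (13)–(15). In particular $a$ decreases, so $z\ge c_0a(t)$ on $\partial B_\rho\times[0,t]$. Corollary 6 gives (d) in $B_\rho$. Outside $B_\rho$, $u$ is bounded by (11).

**Proof of (b).** We have

$$Y_i'=\Big(-\mu_i-\frac d{dt}\log\beta_i(a)\Big)Y_i-\frac{\langle F,\phi_i\rangle}{\beta_i(a)}.$$

If $\mu_i<\mu$, then (a) and (14) give $Y_i'=(\mu-\mu_i+o(1))Y_i+o(1)$.

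If $\mu_i=\mu$, then $|\phi_i|\le Cr^\alpha$ by Lemma 4. So (a) and (13) give $Y_i'=(\theta\mu+o(1))Y_i+o(1)$.

In both cases (b) follows.

**Proof of (c).** By (a), $a(s)\le e^{\mu''(t-s)}a(t)$ for $s\le t$, where $\mu''=(\mu+\mu')/2$. Duhamel's formula with (8), (9) and (14) gives

$$\|\Pi z(t)\|_1\le Ce^{-\mu't}a_0^{1+1/\ell}+C\varepsilon_0^2\int_0^te^{-\mu'(t-s)}a(s)\,ds\le C\varepsilon_0^2\,a(t).$$

Since $|Y|\le3$, it follows that

$$\|\eta(t)\|_1\le C\varepsilon_0a(t).\tag{16}$$

The equation for $\eta$ is

$$\eta_t+A\eta=-F+\langle F,\phi\rangle\phi.\tag{17}$$

Let $t_0=(t-1)_+$. Since $F\ge0$ and the semigroup preserves positivity,

$$\eta(t)\le e^{-(t-t_0)A}\eta(t_0)+C\varepsilon_0a(t)\le C\varepsilon_0a(t)\quad\text{in }\Omega.$$

In the last step we used (16) and the $L^1\to L^\infty$ bound if $t\ge1$, and (9) if $t<1$.

On $\Omega\setminus B_{\rho/2}$, equation (17) is uniformly parabolic with bounded coefficients, and $\eta=0$ on $\partial\Omega$. By (12) and (14), its right side there is $O(\varepsilon_0a(t))$ on $[t_0,t]$. We apply the local maximum estimate up to the parabolic boundary [L, Chapter VI]. It bounds the supremum on a smaller set by the $L^1$ norm, the supremum of the right side, and, if $t<1$, the supremum of the initial values. By (16) and (9),

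$$|\eta(t)|\le C\varepsilon_0a(t)\quad\text{in }\Omega\setminus B_\rho.$$

For small $a_0$ this proves (c). ∎

### Choice of the parameter

Fix a small $a_0$, and let $T_*(\xi)$ be the supremum of the good times. By (9), $T_*(\xi)>0$.

Suppose that $T_*(\xi)<\infty$. By (a), $a$ is bounded away from zero on $[0,T_*)$. By (d), $u$ is bounded there, so it continues past $T_*$. By (a) and (c), all the inequalities in (10) other than $|Y|\le3$ are strict at $T_*$. Hence $|Y(T_*)|=3$.

Assume now that $T_*(\xi)<\infty$ for every $\xi\in[-2,2]^N$. Let $\tau(\xi)<T_*(\xi)$ be the first time at which $|Y|\ge1$. Then $|Y|<1$ on $[0,\tau)$, and $|Y|>1$ on $(\tau,T_*]$ by (b). Continuous dependence on the data shows that $\tau$ is continuous. So

$$\Phi(\xi)=Y(\tau(\xi))$$

is a continuous map from $[-2,2]^N$ to $\mathbb R^N\setminus\{0\}$. On the boundary of the cube, (9) gives $\tau=0$ and $|\Phi(\xi)-\xi|<1$. Hence $\Phi$ has Brouwer degree one with respect to $0$ and must vanish somewhere, a contradiction.

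Thus $T_*(\xi)=\infty$ for some $\xi$. The corresponding solution is global and classical. It is positive for $t>0$ by the strong maximum principle.

### Convergence and growth rate

By (a), $t^{-1}\log a(t)\to-\mu$. If $p>p_{JL}$, the error in (a) is integrable in time, so $a(t)\asymp e^{-\mu t}$.

By (11), $|u-u_*|\le C_2a(t)r^{-\gamma}$, which gives the convergence to $u_*$. In $B_\rho$ it also gives

$$u\ge r^{-m}\big(\tfrac L2-C_2a\,r^{-\ell}\big).$$

Evaluate this at $r^\ell=4C_2a/L$ and combine it with (d). For every admissible $\delta$,

$$c\,a(t)^{-m/\ell}\le\|u(t)\|_\infty\le C(u_0,\delta)\,a(t)^{-m/(\ell-\delta)}.$$

If $p>p_{JL}$, take $\delta=0$. If $p=p_{JL}$, take logarithms, let $t\to\infty$, and then let $\delta\to0$. This proves Theorem 3, and with it Theorem 1. ∎

## 6. The role of the Joseph–Lundgren exponent

The solutions above stay below $u_*$ near the origin. Singular pairs also exist for $p_S<p<p_{JL}$ when $n\ge4$, but there they cannot be approached in this way.

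**Proposition 8.** *Let $p_S<p<p_{JL}$ and let $(\Omega,u_*)$ be a singular pair. No global classical solution of (1) converges to $u_*$ locally uniformly in $\Omega\setminus\{0\}$ while satisfying $u\le u_*$ in a fixed ball $B_\rho$ for all large $t$.*

*Proof.* Here $pL^{p-1}>(n-2)^2/4$. By (2) and the optimality of Hardy's constant, there is an annulus $D\Subset B_\rho\setminus\{0\}$ on which $-\Delta-pu_*^{p-1}$ has first Dirichlet eigenvalue $-2b<0$. Let $\psi>0$ be the eigenfunction.

Suppose such a solution exists. For large $t$, $w=u_*-u$ is positive in $B_\rho\setminus\{0\}$ by the strong maximum principle. In $D$ it satisfies

$$w_t-\Delta w\ge pu^{p-1}w\ge(pu_*^{p-1}-b)w .$$

Hence $\frac d{dt}\int_Dw\psi\,dx\ge b\int_Dw\psi\,dx>0$. This contradicts $w\to0$ in $D$. ∎
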